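\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Four}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\chr}{\mathbf{1}}
\newcommand{\sd}{\triangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Waves with a convex Hamiltonian]{$L^p$-bounds for waves with a convex Hamiltonian:\\ the Miyachi--Peral theorem without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rho$ be an arbitrary norm on $\RR^d$, or more generally a difference of two sublinear functions. We prove that the propagator $\exp(-i\rho(D))$ satisfies local $L^p$-estimates with the Euclidean loss of $(d-1)|1/p-1/2|$ derivatives, endpoint included, in every dimension and for all $1<p<\infty$. No smoothness or curvature is assumed. We also show that the corresponding global estimates hold for all norms and all $1<p<\infty$ if and only if $d\le 3$. Results of this kind were previously available in the plane.

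In dimensions two and three we moreover determine, for each convex body $K$, exactly how many derivatives are lost in $L^1$ when $\rho$ is the support function of $K$. The answer is a convergence condition involving the volume of the Hilbert geometry of $K$.

The proofs replace the second dyadic decomposition of Seeger, Sogge and Stein by a decomposition into ellipsoids, obtained from a self-concordant barrier.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the results}

Let $d\ge2$, and let $\rho:\RR^d\to\RR$ be continuous and positively homogeneous of degree one. The half-wave equation with Hamiltonian $\rho$,
\[
i\partial_t u=\rho(D)u,
\]
is solved by the Fourier multiplier operators $\exp(-it\rho(D))$. They are unitary on $L^2(\RR^d)$, but on other Lebesgue spaces they usually lose derivatives. To measure the loss one fixes $t=1$ and asks for which $s$ the operator
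\begin{equation}\label{eq:T}
T=a(D)\exp(-i\rho(D)),\qquad a\in S^{-s},
\end{equation}
is bounded on $L^p$. Here $S^m$ is the class of smooth functions on $\RR^d$ with $|\partial^\alpha a(\xi)|\le C_\alpha\jb{\xi}^{m-|\alpha|}$ for all $\alpha$, and $\jb{\xi}=(1+|\xi|^2)^{1/2}$.

For the Euclidean norm and $1<p<\infty$, Miyachi \cite{Mi} and Peral \cite{Pe} showed that the answer is
\[
s\ge s_p:=(d-1)|1/p-1/2|.
\]
Beals \cite{Be} extended the estimate to smooth phases under a curvature assumption. Seeger, Sogge and Stein \cite{SSS} proved it for all nondegenerate Fourier integral operators, and in particular for every $\rho$ that is smooth off the origin.

The situation is different when $\rho$ is only known to be convex. In the plane there is a well-developed theory. Seeger and Ziesler \cite{SZ} treated the Riesz means associated with an arbitrary convex domain, and introduced a dimension $\kappa\in[0,1/2]$ which counts the caps needed to cover its boundary. Cladek \cite{Cl} studied \eqref{eq:T} when $\rho$ is the Minkowski functional of such a domain. She proved that $T$ has an integrable kernel when $s>\kappa$, and obtained a Hardy space estimate at the order $s=1/2$. Both works rest on a subdivision of the boundary curve into consecutive arcs. To the best of our knowledge, for $d\ge3$ it has remained open whether the Miyachi--Peral theorem holds for an arbitrary norm, even locally and for $s>s_p$.

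We answer this question in all dimensions. Write $h_K(\xi)=\max_{y\in K}y\cdot\xi$ for the support function of a nonempty compact convex set $K\subseteq\RR^d$, and let $\cP$ be the class of all differences
\begin{equation}\label{eq:rho}
\rho=h_{K_1}-h_{K_2}.
\end{equation}
This class contains all norms. It also contains all $1$-homogeneous functions that are $C^{1,1}$ on the unit sphere, and the ordered eigenvalues of every Hermitian pencil $\xi_1M_1+\dots+\xi_dM_d$.

\begin{thm}\label{thm:main}
Let $\rho\in\cP$, let $1<p<\infty$, and let $T$ be as in \eqref{eq:T}.
\begin{enumerate}[label=(\roman*)]
\item\label{en:local} If $s\ge s_p$, then $\chr_BT\chr_B$ is bounded on $L^p(\RR^d)$ for every ball $B$.
\item\label{en:global} If $s\ge s_p$ and $s_p<1$, then $T$ is bounded on $L^p(\RR^d)$. For $d\le3$ this covers all $p\in(1,\infty)$.
\item\label{en:hardy} If $d\le3$ and $s\ge(d-1)/2$, then $T$ maps the Hardy space $H^1(\RR^d)$ boundedly into $L^1(\RR^d)$.
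\end{enumerate}
The bounds are uniform as $K_1,K_2$ range over the compact convex subsets of a fixed ball and $a$ ranges over a bounded subset of $S^{-s}$.
\end{thm}

The example $\rho(\xi)=|\xi|$ shows that $s_p$ cannot be lowered. The distinction between local and global estimates is also necessary.

\begin{thm}\label{thm:counter}
For every $d\ge4$ there is a norm $\rho$ on $\RR^d$ such that $\jb{D}^{-s}\exp(-i\rho(D))$ is unbounded on $L^p(\RR^d)$ for all $s\in\RR$ and all $p\in[1,200/199]$.
\end{thm}

Thus the global Miyachi--Peral theorem holds for all norms on $\RR^d$ precisely when $d\le3$. We do not determine the exact range of $p$ for the global estimate when $d\ge4$, and the range in Theorem \ref{thm:counter} has not been optimised.

For an individual Hamiltonian the loss can be smaller than the Euclidean one. In $L^1$ and in low dimensions we can identify it exactly. By a convex body we mean a compact convex set with nonempty interior.

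\begin{thm}\label{thm:exact}
Let $K\subseteq\RR^d$ be a convex body and let $s\ge0$. If the operator $\jb{D}^{-s}\exp(-ih_K(D))$ is bounded on $L^1(\RR^d)$, then
\begin{equation}\label{eq:hilbert}
\int_K\frac{\dist(y,\partial K)^s}{|K\cap(2y-K)|}\,dy<\infty.
\end{equation}
If $d\le3$, then the converse holds as well.
\end{thm}

\begin{rem}
For a ball, \eqref{eq:hilbert} is the classical condition $s>(d-1)/2$. In general $K\cap(2y-K)$ is the Macbeath region of $y$ \cite{Mac}, and $dy/|K\cap(2y-K)|$ is comparable to the volume of the Hilbert geometry of $K$. So the critical $s$ in \eqref{eq:hilbert} is half the upper volume entropy of that geometry, for which see \cite{VW}. Since Theorem \ref{thm:exact} applies to every body and decides the endpoint, it sharpens the $L^1$-result of \cite{Cl} also in the plane.
\end{rem}

\subsection{Some heuristics}\label{ss:heuristics}

The main task is to show that the part of the propagator with $|\xi|\simeq\lambda$ has a kernel of local $L^1$-norm $O(\lambda^{(d-1)/2})$. For smooth $\rho$, one splits the annulus as in \cite{SSS} into $\lambda^{(d-1)/2}$ sectors of aperture $\lambda^{-1/2}$. On each sector the phase is linear up to a harmless error, so the sector produces a wave packet of bounded $L^1$-norm.

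Two things go wrong for a convex phase. First, $\nabla\rho$ may jump inside a sector. The sets on which $\rho$ is nearly linear then have very different sizes and shapes. They are dual to Macbeath regions near $\partial K$, whose use in covering arguments goes back to \cite{ELR}. It is known in convex geometry that $O(\lambda^{(d-1)/2})$ such regions suffice at depth $1/\lambda$; see \cite{AFM}.

The second difficulty is more serious. After subtracting a linear function and rescaling, we are left with a bounded convex function, and in general this has only about $3/2$ derivatives in $L^2$. So the proportion of the $L^2$-mass of a packet that lies outside the $N$-fold dilate of its natural support can be as large as $N^{-3}$. For large $d$ the packets need not be integrable, and their tails have to be added by orthogonality.

Suppose that $\rho=h_K$, and consider the points at distance about $1/\mu$ from the wave front $\partial K$, where $1\le\mu\le\lambda$. They occupy a volume $O(1/\mu)$. The Cauchy--Schwarz inequality is therefore effective there if the proportion of the mass that reaches them is smaller than $\mu/\lambda$. Let $1/\tau$ be the dilation that a given packet needs in order to reach them. It turns out that the average of $\tau^2$ over the frequency annulus is $O(\mu/\lambda)$. The tails cost $\tau^3$, so we gain unless $\tau$ is rather large. The packets with large $\tau$ fill only a small part of the annulus. This will imply that there are few of them, and their central parts can be added in $L^1$.

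\subsection{Sketch of the proof}

In Section \ref{s:prelim} we recall the self-concordant barriers of Nesterov and Nemirovskii \cite{NN} and prove the Fourier decay mentioned above. The Legendre transform $\Phi$ of a barrier for $K$ serves as a regularisation of $h_K$. In Section \ref{s:cells} we use its Hessian to divide frequency space into ellipsoids. The change of variables $\xi\mapsto\nabla\Phi(\xi)$ bounds their number, and an integration by parts bounds the average of $\tau^2$.

Section \ref{s:kernel} turns these two facts into $L^1$-estimates for the dyadic kernels, with a power gain off suitable exceptional sets. In Section \ref{s:low} we apply the same argument to second differences of $h_K$, and deduce that the packets are integrable when $d\le3$.

Theorems \ref{thm:main} and \ref{thm:exact} are proved in Section \ref{s:proofs}. The passage from kernel bounds to Hardy space bounds follows \cite{SSS}. The necessity of \eqref{eq:hilbert} comes from the positivity of $h_K(\xi)-y\cdot\xi$ for $y\in K$, which allows us to pass to complex times. Section \ref{s:counter} contains the construction for Theorem \ref{thm:counter}.

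\subsection{Notation}

We write $\BB$ for the closed unit ball, $|S|$ for Lebesgue measure, and $\chr_S$ for an indicator function. The inverse Fourier transform is $\check m(x)=\Four^{-1}m(x)=(2\pi)^{-d}\int e^{ix\cdot\xi}m(\xi)\,d\xi$. For a symmetric matrix $H$ we set $H[v]=Hv\cdot v$, and inequalities between matrices refer to these quadratic forms. Second differences are denoted by
\[
\sd_eg=g(\cdot+e)+g(\cdot-e)-2g.
\]
The parameters $\lambda,\mu,R$ range over $\{1,2,4,\dots\}$. Constants implicit in $\lesssim$ and $\simeq$ may depend on $d$, on fixed cutoffs, and on the order and finitely many seminorms of a symbol. They are independent of the convex sets, except where we write $\lesssim_K$ or $\simeq_K$. Finally we set
\[
\sigma=\max\{1/2,(d-3)/2\},\qquad \epsilon=1/(4\sigma+6).
\]

\section{Preliminaries}\label{s:prelim}

\subsection{Self-concordant barriers}

A $\nu$-self-concordant barrier for a convex body $K$ is a convex $C^3$ function $F$ on the interior of $K$ that tends to $+\infty$ at $\partial K$ and satisfies
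\[
|\partial_v^3F|\le2F''[v]^{3/2},\qquad |\partial_vF|^2\le\nu F''[v]\qquad\text{for all }v\in\RR^d.
\]
We take the following facts from \cite[Chapter 2]{NN}.

\begin{prp}\label{prp:barrier}
There is $\nu\ge1$, depending only on $d$, such that every convex body $K\subseteq\RR^d$ has a $\nu$-self-concordant barrier $F$. Its Hessian is positive definite and $\nabla F$ is a diffeomorphism onto $\RR^d$. Let $\Phi$ be the Legendre transform of $F$, and for $\xi\in\RR^d$ put $y=\nabla\Phi(\xi)$ and $H=\Phi''(\xi)=F''(y)^{-1}$. Then:
\begin{enumerate}[label=(\roman*)]
\item\label{en:dikin} $y+H^{1/2}\BB\subseteq K\cap(2y-K)\subseteq y+(1+3\nu)H^{1/2}\BB$.
\item\label{en:param} $H[\xi]\le\nu$ and $0\le h_K(\xi)-y\cdot\xi\le\nu$.
\item\label{en:slow} If $H[v]\le1/4$, then $H/4\le\Phi''(\xi+v)\le4H$. Likewise, if $F''(y)[v]\le1/4$, then $F''(y)/4\le F''(y+v)\le4F''(y)$.
\end{enumerate}
\end{prp}

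\begin{lem}\label{lem:linear}
With this notation,
\begin{gather}
0\le h_K(\xi+v)-y\cdot(\xi+v)\lesssim1\qquad\text{if }H[v]\le1/4,\label{eq:linear}\\
\Phi''(\xi/\Lambda)\lesssim\Lambda^2\,\Phi''(\xi)\qquad\text{if }\Lambda\ge1.\label{eq:monotone}
\end{gather}
\end{lem}

\begin{proof}
Let $H[v]\le1/4$ and $\eta=\xi+v$. The lower bound in \eqref{eq:linear} holds because $y\in K$. By Proposition \ref{prp:barrier}\ref{en:param} and \ref{en:slow},
\[
h_K(\eta)-y\cdot\eta\le\nu+\int_0^1\Phi''(\xi+tv)v\cdot\eta\,dt\le\nu+4H[v]^{1/2}H[\eta]^{1/2}\le\nu+2\sqrt\nu+1.
\]
This proves \eqref{eq:linear}. Applying it to $\pm v$ gives $\sd_vh_K(\xi)\lesssim1$.

Now let $\xi_0,w\in\RR^d$ be arbitrary. Proposition \ref{prp:barrier}\ref{en:dikin} gives
\[
h_K(\xi_0\pm w)\ge\nabla\Phi(\xi_0)\cdot(\xi_0\pm w)+\Phi''(\xi_0)[\xi_0\pm w]^{1/2}.
\]
Adding these and using the triangle inequality, we get $\sd_wh_K(\xi_0)\ge2\Phi''(\xi_0)[w]^{1/2}-2\nu$. For $\xi_0=\xi/\Lambda$ and $w=v/\Lambda$ the left-hand side is $O(1/\Lambda)$ by homogeneity. Hence $\Phi''(\xi/\Lambda)[v/\Lambda]\lesssim1$, which is \eqref{eq:monotone}.
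\end{proof}

\subsection{Fourier decay for convex phases}

Fix a smooth function $\chi_*$ with $0\le\chi_*\le1$, equal to $1$ on $\frac14\BB$ and supported in $\frac5{16}\BB$. For functions $b$ supported in $\frac1{16}\BB$, define
\[
\|b\|_*=\|b\|_\infty+\sup_{0<|e|\le1/16}|e|^{-3/2}\|\sd_eb\|_2.
\]
The next two lemmas are versions of the classical arguments of Bernstein and Zygmund for absolutely convergent Fourier series.

\begin{lem}\label{lem:convex}
Let $g=g_1-g_2$, where $g_1,g_2$ are convex on $\frac12\BB$ and $|g_1|,|g_2|\lesssim1$. Then $g_1,g_2$ have Lipschitz constant $O(1)$ on $\frac38\BB$. Moreover, for $|e|\le1/16$ and $c\in C^2$ supported in $\frac1{16}\BB$,
\[
\|\sd_eg\|_{L^2(\frac14\BB)}\lesssim|e|^{3/2},\qquad \|c\exp(-ig)\|_*+\|c\,\sd_eg\|_*\lesssim\|c\|_{C^2}.
\]
\end{lem}

\begin{proof}
The Lipschitz bound follows from the monotonicity of difference quotients. Together with convexity it gives $0\le\sd_eg_i\lesssim|e|$ on $\supp\chi_*$. Also
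\[
\int\chi_*\,\sd_eg_i=\int g_i\,\sd_e\chi_*\lesssim|e|^2.
\]
The product of these two bounds yields the first estimate.

The product and chain rules for second differences of Lipschitz functions give $|\sd_e(c\exp(-ig))|\lesssim\|c\|_{C^2}(|\sd_eg|+|e|^2)$, and the left-hand side vanishes off $\frac18\BB$. This bounds $\|c\exp(-ig)\|_*$. The same reasoning applies to $c\,g(\cdot+v)$ for $|v|\le1/16$, and $c\,\sd_eg$ is a combination of three such functions.
\end{proof}

\begin{lem}\label{lem:split}
Let $b$ be supported in $\frac1{16}\BB$, with $\|b\|_*\le1$, and let $N\ge1$. Then $b=b^1+b^2+b^3$, where
\begin{gather*}
\supp\check b^1\subseteq N\BB,\qquad \|\check b^1\|_1\lesssim N^\sigma,\\
\supp b^2\subseteq\tfrac12\BB,\qquad \|b^2\|_2\lesssim N^{-3/2},\qquad \|\check b^3\|_1\lesssim N^{-1}.
\end{gather*}
\end{lem}

\begin{proof}
By Plancherel's theorem, $\int\sin^4(e\cdot x/2)|\check b(x)|^2\,dx\lesssim|e|^3$. Averaging over the ball $|e|\le1/(16r)$ gives
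\begin{equation}\label{eq:tail}
\int_{|x|\ge r/2}|\check b|^2\lesssim r^{-3},\qquad r\ge1.
\end{equation}
Let $\theta$ be smooth, equal to $1$ on $\frac12\BB$ and supported in $\BB$. Define
\[
\check b^1=\theta(\cdot/N)\check b,\qquad b^2=\chi_*(b-b^1),\qquad b^3=(\chi_*-1)b^1.
\]
These add up to $b$, since $\chi_*b=b$. The bound for $b^2$ is immediate from \eqref{eq:tail}. By \eqref{eq:tail} and the Cauchy--Schwarz inequality, the shell $|x|\simeq r$ contributes $O(r^{(d-3)/2})$ to $\|\check b^1\|_1$. Summing over dyadic $r\lesssim N$ gives the bound for $b^1$.

Finally, $b^1$ is the convolution of $b$ with a Schwartz function at scale $1/N$. So $|\partial^\alpha b^1(\zeta)|\lesssim_{\alpha,L}(N|\zeta|)^{-L}$ for $|\zeta|\ge1/4$ and all $\alpha,L$. Every Schwartz seminorm of $b^3$ is therefore $O(N^{-1})$.
\end{proof}

\section{A frequency decomposition adapted to the phase}\label{s:cells}

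In this section and the next two, $\rho$ is as in \eqref{eq:rho}, where $K_1\subseteq\BB$ is a convex body and $K_2\subseteq\BB$ is either a convex body or $\{0\}$. Let $\Phi_1,\Phi_2$ be given by Proposition \ref{prp:barrier}. If $K_2=\{0\}$ we take $\Phi_2=0$, which trivially has all the properties that we use. Note that $\Phi_i''\le I$, by Proposition \ref{prp:barrier}\ref{en:dikin}.

\subsection{The cells}

Set
\[
\Phi=\Phi_1+\Phi_2,\qquad G(\xi)=\Phi''(\xi)+\jb{\xi}^{-2}I,\qquad U(\xi,r)=\xi+rG(\xi)^{-1/2}\BB.
\]
Then $\jb{\xi}^{-2}I\le G(\xi)\le3I$. By Proposition \ref{prp:barrier}\ref{en:slow},
\begin{equation}\label{eq:slow}
\tfrac14G(\xi)\le G(\eta)\le4G(\xi),\quad \tfrac12\jb{\xi}\le\jb{\eta}\le\tfrac32\jb{\xi}\qquad\text{for }\eta\in U(\xi,\tfrac12).
\end{equation}
So $G$ is a slowly varying metric, and the construction of \cite[Section 1.4]{Ho} applies, as follows.

Choose a maximal family of points $\xi_j$ for which the ellipsoids $U(\xi_j,1/400)$ are disjoint. By \eqref{eq:slow}, the ellipsoids $U(\xi_j,1/32)$ cover $\RR^d$, and a comparison of volumes shows that the \emph{cells} $U_j=U(\xi_j,1/2)$ have bounded overlap. Write
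\[
A_j=G(\xi_j)^{1/2},\qquad y_j=\nabla\Phi_1(\xi_j)-\nabla\Phi_2(\xi_j),\qquad J_\lambda=\{j:\lambda\le\jb{\xi_j}<2\lambda\}.
\]
Thus $|U_j|\simeq(\det A_j)^{-1}$ and $|y_j|\le2$. Dividing bump functions by their sum, we obtain a partition of unity $\{\phi_j\}$ such that the functions $\zeta\mapsto\phi_j(\xi_j+A_j^{-1}\zeta)$ are supported in $\frac1{16}\BB$ and have uniformly bounded derivatives of each order.

\begin{prp}\label{prp:count}
We have
\begin{equation}\label{eq:volumes}
\sum_{j\in J_\lambda}|U_j|\lesssim\lambda^d,\qquad \sum_{j\in J_\lambda}\det A_j\lesssim\lambda^{-1}.
\end{equation}
Consequently, for every $J\subseteq J_\lambda$,
\begin{equation}\label{eq:count}
\#J\lesssim\Big(\lambda^{-1}\sum_{j\in J}|U_j|\Big)^{1/2}\lesssim\lambda^{(d-1)/2}.
\end{equation}
\end{prp}

\begin{proof}
The cells with $j\in J_\lambda$ lie in $\Omega=\{\lambda/2\le\jb{\xi}\le3\lambda\}$. This gives the first bound, and also
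\[
\sum_{j\in J_\lambda}\det A_j\simeq\sum_{j\in J_\lambda}|U_j|\det G(\xi_j)\lesssim\int_\Omega\det(\Phi''(\xi)+\lambda^{-2}I)\,d\xi.
\]
The last integral is the volume of the image of $\Omega$ under the injective map $\xi\mapsto\nabla\Phi(\xi)+\lambda^{-2}\xi$. This image lies in $5\BB$, so we may suppose that $\lambda\ge4$.

Let $K=K_1+K_2$. The point $\nabla\Phi(\xi)$ belongs to $K$ and satisfies $\xi\cdot\nabla\Phi(\xi)\ge h_K(\xi)-2\nu$. It therefore lies within $2\nu/|\xi|$ of $\partial K$. So the image is contained in an $O(1/\lambda)$-neighbourhood of $\partial K$. That neighbourhood has volume $O(1/\lambda)$, by the coarea formula and the monotonicity of surface area for convex sets.

Finally, \eqref{eq:count} follows from \eqref{eq:volumes} and the Cauchy--Schwarz inequality, because $|U_j|\det A_j\simeq1$.
\end{proof}

\subsection{Comparison of two frequency scales}\label{ss:twoscales}

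Fix $\mu\le\lambda$ and put $\Lambda=\lambda/\mu$. For each $j\in J_\lambda$ choose an index $l=l(j)$ with $\xi_j/\Lambda\in U(\xi_l,1/32)$. By \eqref{eq:slow}, it belongs to
\[
L_\mu=\{l:\mu/2\le\jb{\xi_l}<8\mu\}.
\]
The quantity $\tau$ of Section \ref{ss:heuristics} is made precise by the operator norm
\[
\tau_j=\|A_{l(j)}^{-1}A_j\|.
\]

\begin{prp}\label{prp:twoscales}
There is $C_0$, depending only on $d$, such that $y_j\in y_{l(j)}+C_0A_{l(j)}\BB$ for all $j\in J_\lambda$. Moreover, for all $N\ge1$,
\begin{gather}
\sum_{j\in J_\lambda}|U_j|\,\tau_j^2\lesssim\lambda^d\Lambda^{-1},\label{eq:tau}\\
\#\{j\in J_\lambda:\tau_j>1/N\}\lesssim N\Lambda^{-1/2}\lambda^{(d-1)/2}.\label{eq:bad}
\end{gather}
\end{prp}

\begin{proof}
We first show that, for $i=1,2$ and every $l$,
\begin{equation}\label{eq:gradient}
|A_l^{-1}(\nabla\Phi_i(\xi)-\nabla\Phi_i(\xi_l))|\lesssim1\qquad\text{if }\eta:=\xi/\Lambda\in U(\xi_l,3/8).
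\end{equation}
Put $z=\nabla\Phi_i(\xi)$ and $z_l=\nabla\Phi_i(\xi_l)$; both points lie in $K_i$. By Proposition \ref{prp:barrier}\ref{en:param} and homogeneity,
\[
z\cdot\eta\ge h_{K_i}(\eta)-\nu/\Lambda\ge z_l\cdot\eta-\nu.
\]
If $|A_lv|\le1/8$, then \eqref{eq:linear} gives
\[
z\cdot(\eta+v)\le h_{K_i}(\eta+v)\le z_l\cdot(\eta+v)+O(1).
\]
Subtracting, we find $(z-z_l)\cdot v\lesssim1$ for all such $v$, which is \eqref{eq:gradient}. The case $\xi=\xi_j$ gives the assertion about $y_j$.

We turn to \eqref{eq:tau}. For $l=l(j)$ we have $A_l^{-2}\lesssim\mu^2I$, whence
\begin{equation}\label{eq:trace}
\tau_j^2\le\tr(A_l^{-2}A_j^2)=\tr(A_l^{-2}\Phi''(\xi_j))+O(\Lambda^{-2}).
\end{equation}
By \eqref{eq:volumes}, the last term contributes $O(\lambda^d\Lambda^{-2})$ to \eqref{eq:tau}.

From \eqref{eq:monotone} we obtain $G(\xi_j/\Lambda)\lesssim\Lambda^2G(\xi_j)$. Hence, for a small constant $c>0$, the ellipsoid $U(\xi_j,c)$ is contained in $\Lambda U(\xi_l,1/4)$. On it we have $\Phi''(\xi_j)\le4\Phi''(\xi)$. By bounded overlap, for each $l$,
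\[
\sum_{j:\,l(j)=l}|U_j|\tr(A_l^{-2}\Phi''(\xi_j))\lesssim\int\chi_*\big(A_l(\xi/\Lambda-\xi_l)\big)\tr(A_l^{-2}\Phi''(\xi))\,d\xi.
\]
The trace on the right is the divergence of $A_l^{-2}(\nabla\Phi(\xi)-\nabla\Phi(\xi_l))$. After an integration by parts, the integral becomes
\[
-\Lambda^{-1}\int(\nabla\chi_*)\big(A_l(\xi/\Lambda-\xi_l)\big)\cdot A_l^{-1}\big(\nabla\Phi(\xi)-\nabla\Phi(\xi_l)\big)\,d\xi,
\]
and by \eqref{eq:gradient} this is $O(\Lambda^{d-1}|U_l|)$. Since $\sum_{l\in L_\mu}|U_l|\lesssim\mu^d$, we obtain \eqref{eq:tau}.

By \eqref{eq:tau}, the cells with $\tau_j>1/N$ have total volume $O(N^2\lambda^d/\Lambda)$. So \eqref{eq:bad} follows from \eqref{eq:count}.
\end{proof}

Since $\|A_j\|\le\sqrt3\,\tau_j$, the case $\mu=1$ gives
\begin{equation}\label{eq:unit}
\sum_{j\in J_\lambda}|U_j|\,\|A_j\|^2\lesssim\lambda^{d-1},\qquad \#\{j\in J_\lambda:\|A_j\|>1/N\}\lesssim N\lambda^{(d-2)/2}.
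\end{equation}

\section{$L^1$-estimates for the dyadic kernels}\label{s:kernel}

Let $a\in S^m$, with $m\in\RR$. We decompose the kernel $k=\Four^{-1}(ae^{-i\rho})$ as
\[
k=\sum_\lambda k_\lambda,\qquad k_\lambda=\sum_{j\in J_\lambda}w_j,\qquad w_j=\Four^{-1}(\phi_jae^{-i\rho}).
\]
For $j\in J_\lambda$ define $b_j$ by
\[
\widehat{w_j}(\xi)=\lambda^me^{-iy_j\cdot\xi}\,b_j(A_j(\xi-\xi_j)).
\]
Then
\begin{equation}\label{eq:packet}
|w_j(x)|=\lambda^m(\det A_j)^{-1}\,|\check b_j(A_j^{-1}(x-y_j))|.
\end{equation}
Moreover $b_j=c_j\exp(-i(g_{j,1}-g_{j,2}))$, where, with $\xi=\xi_j+A_j^{-1}\zeta$,
\begin{equation}\label{eq:g}
c_j(\zeta)=\lambda^{-m}\phi_j(\xi)a(\xi),\qquad g_{j,i}(\zeta)=h_{K_i}(\xi)-\nabla\Phi_i(\xi_j)\cdot\xi.
\end{equation}
The $c_j$ have uniformly bounded derivatives, because $\|A_j^{-1}\|\le2\lambda$. The $g_{j,i}$ are convex, and uniformly bounded on $\frac12\BB$ by \eqref{eq:linear}. So $\|b_j\|_*\lesssim1$, by Lemma \ref{lem:convex}.

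Our exceptional sets are
\[
E_\mu=\bigcup_{l\in L_\mu}\big(y_l+(C_0+1)A_l\BB\big).
\]
For $l\in L_\mu$ we have $A_l\ge(8\mu)^{-1}I$. Hence \eqref{eq:volumes} gives
\begin{equation}\label{eq:exceptional}
|E_\mu+\mu^{-1}\BB|\lesssim\mu^{-1}.
\end{equation}

\begin{prp}\label{prp:kernel}
For all $\mu\le\lambda$ and all $R$,
\begin{align}
\|k_\lambda\|_{L^1(8\BB\setminus E_\mu)}&\lesssim\lambda^{m+(d-1)/2}(\mu/\lambda)^\epsilon,\label{eq:off}\\
\|k_\lambda\|_{L^1(8\BB)}&\lesssim\lambda^{m+(d-1)/2},\label{eq:near}\\
\|k_\lambda\|_{L^1(\{4R\le|x|\le16R\})}&\lesssim\lambda^{m+(d-1)/2-\epsilon}R^\sigma.\label{eq:far}
\end{align}
\end{prp}

\begin{proof}
The factor $\lambda^m$ plays no role, so we write the proof for $m=0$. With the notation of Section \ref{ss:twoscales}, let $S$ be a measurable set that is disjoint from all the ellipsoids $y_j+RA_{l(j)}\BB$, $j\in J_\lambda$. We claim that
\begin{equation}\label{eq:key}
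\|k_\lambda\|_{L^1(S)}\lesssim\lambda^{(d-1)/2}\Lambda^{-\epsilon}\big(R^\sigma+R^{-3/2}(\mu|S|)^{1/2}\big).
\end{equation}

Let $N=\Lambda^{2\epsilon}$, so that $N^{-1/2}=N^{\sigma+1}\Lambda^{-1/2}=\Lambda^{-\epsilon}$. Apply Lemma \ref{lem:split} to $b_j$ with the parameter
\[
N_j=R\max\{N,1/\tau_j\},
\]
and let $w_j=w_j^1+w_j^2+w_j^3$ be the corresponding decomposition.

The function $w_j^1$ is supported in $y_j+N_jA_j\BB$. If $\tau_j\le1/N$, this ellipsoid is contained in $y_j+RA_{l(j)}\BB$ and misses $S$. For the other indices $N_j=RN$, so \eqref{eq:bad} gives
\[
\sum_{j\in J_\lambda}\|w_j^1\|_{L^1(S)}\lesssim(RN)^\sigma N\Lambda^{-1/2}\lambda^{(d-1)/2}=R^\sigma\Lambda^{-\epsilon}\lambda^{(d-1)/2}.
\]

The Fourier transform of $w_j^2$ is supported in $U_j$, and
\[
\|w_j^2\|_2^2\lesssim|U_j|N_j^{-3}\le R^{-3}N^{-1}|U_j|\,\tau_j^2.
\]
By bounded overlap and \eqref{eq:tau},
\[
\Big\|\sum_{j\in J_\lambda}w_j^2\Big\|_{L^1(S)}\lesssim|S|^{1/2}\big(R^{-3}N^{-1}\lambda^d\Lambda^{-1}\big)^{1/2}=R^{-3/2}(\mu|S|)^{1/2}\Lambda^{-\epsilon}\lambda^{(d-1)/2}.
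\]

Lastly, $\sum_{j\in J_\lambda}\|w_j^3\|_1\lesssim N^{-1}\lambda^{(d-1)/2}$ by \eqref{eq:count}. This proves \eqref{eq:key}.

Now put $E_{1/2}=8\BB$. By Proposition \ref{prp:twoscales}, we may apply \eqref{eq:key} with $R=1$ and $S=E_{\mu/2}\setminus E_\mu$. In view of \eqref{eq:exceptional}, this gives
\[
\|k_\lambda\|_{L^1(E_{\mu/2}\setminus E_\mu)}\lesssim\lambda^{(d-1)/2}(\mu/\lambda)^\epsilon.
\]
The set $8\BB\setminus E_\mu$ is covered by the sets $E_{\mu'/2}\setminus E_{\mu'}$ with dyadic $\mu'\in[1,\mu]$, so \eqref{eq:off} follows by summation. Since
\[
\|k_\lambda\|_{L^1(E_\lambda)}\le|E_\lambda|^{1/2}\|k_\lambda\|_2\lesssim\lambda^{(d-1)/2},
\]
we also get \eqref{eq:near}.

For \eqref{eq:far}, apply \eqref{eq:key} with $\mu=1$ and $S=\{4R\le|x|\le16R\}$. This is allowed because $|y_j|+R\|A_{l(j)}\|\le2+\sqrt3R<4R$, and we have $R^{-3/2}|S|^{1/2}\lesssim R^\sigma$.
\end{proof}

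\section{Integrability of the packets in low dimensions}\label{s:low}

In this section $d\le3$. Let $\alpha=1/10$ and
\[
\|b\|_W=\int(1+|x|)^\alpha|\check b(x)|\,dx.
\]
This norm is translation invariant and submultiplicative. In dimension three, \eqref{eq:tail} just fails to bound $\|\check b\|_1$. The missing gain comes from the homogeneity of the phase.

\begin{prp}\label{prp:wiener}
Let $\chi\in C_c^\infty(\RR^d)$. Then $\|\chi h_K\|_W\lesssim1$, uniformly over all convex bodies $K\subseteq\BB$.
\end{prp}

\begin{proof}
Let $u=\Four^{-1}(\chi h_K)$. Since $\|u\|_\infty\lesssim1$, it suffices to show that $u$ has $L^1$-norm $O(R^{-1/8})$ on $\{R\le|x|\le2R\}$. On that shell, the average of $\sin^2(e\cdot x/2R)$ over $|e|\le1/32$ is bounded below. So it is enough to prove that
\[
\|\Four^{-1}\sd_{e/R}(\chi h_K)\|_{L^1(2R\BB)}\lesssim R^{-1/8},\qquad|e|\le1/32.
\]
As $h_K$ is Lipschitz, $\sd_{e/R}(\chi h_K)-\chi\,\sd_{e/R}h_K$ is $O(R^{-2})$ and is supported in a fixed compact set. Its contribution is $O(R^{d/2-2})=O(R^{-1/2})$. By scaling and homogeneity, we are left with proving that
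\begin{equation}\label{eq:scaled}
\|\Four^{-1}(\chi(\cdot/R)\,\sd_eh_K)\|_{L^1(2\BB)}\lesssim R^{7/8}.
\end{equation}

Use the partition of unity associated with $K_1=K$ and $K_2=\{0\}$. Only cells with $\jb{\xi_j}\lesssim R$ occur. In the coordinates \eqref{eq:g}, with $a=\chi(\cdot/R)$ and $m=0$, the $j$th piece of the multiplier in \eqref{eq:scaled} is
\[
\tilde b_j=c_j\,\sd_{A_je}\,g_{j,1},
\]
because second differences annihilate linear functions. Since $|A_je|\le1/16$, Lemma \ref{lem:convex} gives $\|\tilde b_j\|_*\lesssim1$ and $\|\tilde b_j\|_2^2\lesssim\|A_j\|^3$.

Let $N=R^{1/4}$. If $\|A_j\|>1/N$, split $\tilde b_j$ by Lemma \ref{lem:split} with parameter $N$. By \eqref{eq:unit} there are $O(NR^{1/2})$ such indices. As $\sigma=1/2$, their terms $\tilde b_j^1$ and $\tilde b_j^3$ contribute $O(N^{3/2}R^{1/2})=O(R^{7/8})$ to \eqref{eq:scaled}.

What remains of the $j$th piece is $\tilde b_j^2$ if $\|A_j\|>1/N$, and $\tilde b_j$ otherwise. In both cases its squared $L^2$-norm is $O(N^{-1}\|A_j\|^2)$. By bounded overlap and \eqref{eq:unit}, these terms contribute at most a constant times
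\[
\Big(N^{-1}\sum_{\jb{\xi_j}\lesssim R}|U_j|\,\|A_j\|^2\Big)^{1/2}\lesssim N^{-1/2}R=R^{7/8}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:low}
With the notation of Section \ref{s:kernel}, we have $\|w_j\|_1\lesssim\jb{\xi_j}^m$ and
\begin{equation}\label{eq:farlow}
\|k_\lambda\|_{L^1(\{|x|\ge4\})}\lesssim\lambda^{m+(d-1)/2-\alpha/4}.
\end{equation}
\end{cor}

\begin{proof}
By \eqref{eq:g}, $g_{j,i}(\zeta)=h_L(A_j\xi_j+\zeta)$, where $L=A_j^{-1}(K_i-\nabla\Phi_i(\xi_j))$. Here $|A_j\xi_j|^2\le2\nu+1$, and $L$ is either $\{0\}$ or a body containing $0$ in its interior.

For $|\zeta|<3/8$, the points of $L$ at which the maximum defining $h_L(A_j\xi_j+\zeta)$ is attained are subgradients of $g_{j,i}$ at $\zeta$. By Lemma \ref{lem:convex} they lie in a fixed ball $C\BB$. So on $\supp\chi_*$ we may replace $L$ by $L\cap C\BB$. Proposition \ref{prp:wiener}, with $\chi=1$ on a large fixed ball, then gives $\|\chi_*g_{j,i}\|_W\lesssim1$. Since $b_j=c_j\exp(-i\chi_*(g_{j,1}-g_{j,2}))$, submultiplicativity yields $\|b_j\|_W\lesssim1$.

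By \eqref{eq:packet}, this proves the bound for $\|w_j\|_1$. It also gives $\|w_j\|_{L^1(\{|x|\ge4\})}\lesssim\lambda^m\|A_j\|^\alpha$, because $|y_j|\le2$. Finally, by \eqref{eq:count} and \eqref{eq:unit},
\[
\sum_{j\in J_\lambda}\|A_j\|^\alpha\lesssim N^{-\alpha}\lambda^{(d-1)/2}+N\lambda^{(d-2)/2},
\]
and $N=\lambda^{1/4}$ gives \eqref{eq:farlow}.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By a dilation we may assume that $K_1,K_2\subseteq\BB$. We may also assume that they are bodies: replace $K_i$ by $(1-\delta)K_i+\delta\BB$ and let $\delta\to0$, using the uniformity of the bounds below.

Let $\beta_0$ be smooth, equal to $1$ on $4\BB$ and supported in $8\BB$. Put $\beta_R=\beta_0(\cdot/2R)-\beta_0(\cdot/R)$. Let $T_0$ and $T_R$ be the operators of convolution with $\beta_0k$ and $\beta_Rk$, so that $T=T_0+\sum_RT_R$.

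\smallskip
\emph{Estimates in $L^2$.} If $a\in S^0$, then $ae^{-i\rho}$ is bounded and Lipschitz. Since $\widehat{\beta_R}$ has integral zero,
\begin{equation}\label{eq:L2}
\|T_0\|_{2\to2}\lesssim1,\qquad\|T_R\|_{2\to2}\lesssim R^{-1}.
\end{equation}

\emph{Estimates in $H^1$.} Now let $a\in S^{-(d-1)/2}$. We claim that
\begin{equation}\label{eq:H1}
\|T_0\|_{H^1\to L^1}\lesssim1,\qquad\|T_R\|_{1\to1}\lesssim R^\sigma.
\end{equation}
The second bound follows by summing \eqref{eq:far} over $\lambda$. For the first, it suffices to test $T_0$ on an atom $f$ with $\supp f\subseteq r\BB$, $\int f=0$ and $\|f\|_2\le r^{-d/2}$. If $r\ge1$, then $T_0f$ is supported in $9r\BB$, and \eqref{eq:L2} gives $\|T_0f\|_1\lesssim1$.

If $r<1$, choose $\mu$ with $\mu\le1/r<2\mu$, and let $E=E_\mu+r\BB$. The multiplier of $T_0$ is $O(\jb{\xi}^{-(d-1)/2})$. We use $|\hat f|\lesssim1$ for $|\xi|\le\mu$ and Plancherel's theorem for $|\xi|>\mu$, and find $\|T_0f\|_2^2\lesssim\mu$. By \eqref{eq:exceptional}, $\|T_0f\|_{L^1(E)}\lesssim1$.

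For the high frequencies off $E$, \eqref{eq:off} gives
\[
\sum_{\lambda\ge\mu}\|(\beta_0k_\lambda)*f\|_{L^1(\RR^d\setminus E)}\lesssim\sum_{\lambda\ge\mu}(\mu/\lambda)^\epsilon\lesssim1.
\]
For the low frequencies, we apply \eqref{eq:near} to $a$ and to the components of $\xi a(\xi)$. This gives $\|\nabla(\beta_0k_\lambda)\|_1\lesssim\lambda$. By the cancellation of $f$,
\[
\sum_{\lambda<\mu}\|(\beta_0k_\lambda)*f\|_1\lesssim\sum_{\lambda<\mu}r\lambda\lesssim1.
\]
This proves \eqref{eq:H1}. If $d\le3$, then $(1-\beta_0)k$ is integrable by \eqref{eq:farlow}, and part \ref{en:hardy} follows.

\smallskip
\emph{Interpolation.} By duality we may assume that $1<p<2$, and we may take $a\in S^{-s_p}$. Apply the analytic interpolation theorem of Fefferman and Stein \cite{FS} to the symbols $a(\xi)\jb{\xi}^{s_p-z(d-1)/2}$, $0\le\operatorname{Re}z\le1$, whose seminorms grow polynomially in $\operatorname{Im}z$. With $\vartheta=2/p-1$, the bounds \eqref{eq:L2} and \eqref{eq:H1} yield
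\[
\|T_0\|_{p\to p}\lesssim1,\qquad\|T_R\|_{p\to p}\lesssim R^{\vartheta\sigma-(1-\vartheta)}.
\]
Only finitely many $T_R$ contribute to $\chr_BT\chr_B$, which proves part \ref{en:local}.

If $d\ge4$, the exponent of $R$ equals $s_p-1$, and summation gives part \ref{en:global}. If $d\le3$, part \ref{en:global} follows by interpolating directly between part \ref{en:hardy} and the $L^2$-bound for $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
The sum of a constant and a symbol of negative order is an $L^1$-multiplier. So dilating the symbol $\jb{\xi}^{-s}$ has no effect on the problem, and we may assume that $K\subseteq\BB$. Take $K_1=K$ and $K_2=\{0\}$. Write $y=\nabla\Phi(\xi)$, $H=\Phi''(\xi)$ and $\delta(y)=\dist(y,\partial K)$. By Proposition \ref{prp:barrier}\ref{en:dikin},
\begin{equation}\label{eq:macbeath}
|K\cap(2y-K)|\simeq(\det H)^{1/2},\qquad\delta(y)\simeq\|H^{-1/2}\|^{-1}.
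\end{equation}

\emph{Sufficiency.} Let $d\le3$. By \eqref{eq:monotone} with $\Lambda=\jb{\xi}$, and the positivity of $\Phi''$ on $\BB$, we have $\jb{\xi}^{-2}I\lesssim_KH$. Hence $G(\xi)\simeq_KH$ and $\jb{\xi}^{-1}\lesssim_K\delta(y)$. We now use Corollary \ref{cor:low} and the change of variables $dy=\det H\,d\xi$:
\[
\|k\|_1\lesssim\sum_j\jb{\xi_j}^{-s}\lesssim\int\jb{\xi}^{-s}(\det G(\xi))^{1/2}\,d\xi\lesssim_K\int_K\frac{\delta(y)^s}{|K\cap(2y-K)|}\,dy.
\]

\emph{Necessity.} Suppose that the operator is bounded on $L^1$. Then $(1-\chi_*(\eta))|\eta|^{-s}e^{-ih_K(\eta)}$ is the Fourier transform of a finite measure $\omega_0$. Fix an integer $n$ with $q:=2n-s>0$, and let $u=\Four^{-1}(|\eta|^qe^{-ih_K(\eta)})$. Then $u-(-\Delta)^n\omega_0$ is a bounded function. Let $\omega$ be the sum of $|\omega_0|$ and Lebesgue measure on $K$.

Choose an even $\psi\in C_c^\infty$, supported in $\frac14\BB$, with $\hat\psi\ge0$ everywhere and $\hat\psi\ge1$ on $(\sqrt\nu+1)\BB$. Fix $y$, and put $D_y=y+\frac14H^{1/2}\BB$. For $1\le t\le2$, the function $\psi_t(x)=\psi(tH^{-1/2}(x-y))$ is supported in $D_y$. By \eqref{eq:macbeath},
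\begin{equation}\label{eq:upper}
|\langle u,\psi_t\rangle|\lesssim\delta(y)^{-2n}\,\omega(D_y).
\end{equation}
On the other hand, by homogeneity,
\[
\langle u,\psi_t\rangle=(2\pi)^{-d}t^qI(t),\qquad I(z)=\int e^{-izg(\zeta)}\,|H^{-1/2}\zeta|^q\,\hat\psi(\zeta)\,d\zeta,
\]
where $g(\zeta)=h_{K-y}(H^{-1/2}\zeta)$.

Since $g\ge0$, the function $I$ is holomorphic in the lower half-plane and continuous up to the real axis, and $|I|\lesssim\delta(y)^{-q}$ there. By \eqref{eq:linear}, $g\lesssim1$ on the ball $H^{1/2}\xi+\frac12\BB$, which is contained in $(\sqrt\nu+1)\BB$. The integrand of $I(-i)$ is nonnegative, and integrating over this ball gives $I(-i)\gtrsim\delta(y)^{-q}$. The two-constants theorem now shows that
\[
\max_{1\le t\le2}|I(t)|\gtrsim\delta(y)^{-q}.
\]
Comparing this with \eqref{eq:upper}, we obtain $\delta(y)^s\lesssim\omega(D_y)$.

By Proposition \ref{prp:barrier}\ref{en:slow}, if $x\in D_y$, then $|D_y|\simeq|D_x|$ and $y$ lies in the concentric double of $D_x$. Fubini's theorem therefore gives
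\[
\int_K\frac{\delta(y)^s}{|K\cap(2y-K)|}\,dy\lesssim\int_K\frac{\omega(D_y)}{|D_y|}\,dy\lesssim\omega(K)<\infty.\qedhere
\]
\end{proof}

\section{Failure of the global estimate in dimension four}\label{s:counter}

Here we prove Theorem \ref{thm:counter}. We perturb the Euclidean norm on $\RR^4$ by many small, weak creases. A crease can carry a rapid oscillation without destroying convexity, and we orient the creases so that they radiate in different directions.

Write $\xi=(\xi',\xi_4)$. For $\Psi\in C_c(\RR^3)$ set $\Psi^\sharp(\xi)=|\xi_4|\Psi(\xi'/\xi_4)$, extended by $0$ where $\xi_4=0$. Fix nonzero real functions $\beta,\tilde\beta\in C_c^\infty((1,2))$ with $\tilde\beta\beta=\beta$, and regard them as functions of $\xi_4$. We write $\|m\|_A=\|\check m\|_1$; this norm is submultiplicative and invariant under invertible linear substitutions. The algebra of $L^p$-multipliers is denoted by $\mathcal M_p$.

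\subsection{A model function}

Fix a nonzero real $\phi\in C_c^\infty(\RR^3)$ supported in the unit ball. For large $\Theta$ put
\[
f_\Theta(z)=\phi(z)\cos(\Theta(z_2+z_3^2)),\qquad v_\Theta=\Four^{-1}(\beta f_\Theta^\sharp).
\]

\begin{lem}\label{lem:model}
We have $\|\tilde\beta f_\Theta^\sharp\|_A\lesssim\Theta^2$. Moreover, there are $c,C>0$ such that, for all large $\Theta$,
\[
\int_Y|v_\Theta|\gtrsim\Theta^{3/2},\qquad\text{where }Y=\{y\in\RR^4:|y_1|\ge c,\ |y|\le C\Theta\}.
\]
\end{lem}

\begin{proof}
The derivatives of order $n$ of $\tilde\beta f_\Theta^\sharp$ are $O(\Theta^n)$ in $L^2$. The first bound follows by the Cauchy--Schwarz inequality with the weight $(1+|y|/\Theta)^3$.

The function $\xi_2/\xi_4+\xi_3^2/\xi_4^2$ has Hessian determinant $-2\xi_4^{-6}$ in the variables $(\xi_2,\xi_3,\xi_4)$. Stationary phase in these variables gives $\|v_\Theta\|_\infty\lesssim\Theta^{-3/2}$. Also $\|v_\Theta\|_2\simeq1$ and $\||y|v_\Theta\|_2\lesssim\Theta$.

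Choose $C$ so large that at most a quarter of $\int|v_\Theta|^2$ comes from $|y|>C\Theta$. The set $\{|y_1|<c,\ |y|\le C\Theta\}$ contributes $O(cC^3)$, which is at most another quarter when $c$ is small. So $\int_Y|v_\Theta|^2\gtrsim1$, and we divide by $\|v_\Theta\|_\infty$.
\end{proof}

\subsection{Construction of two norms}

Let $M=2^{24n}$, where $n$ runs through the large integers, and let $\Theta=M^{3/2}$. Let $Q_M\subseteq\RR^3$ be the cube of side $M^{-1/24}$ centred at $(10M^{-1/24},0,0)$. The doubles of these cubes are disjoint and lie in the unit ball.

For each $M$ we can choose an index set $\mathcal I_M$ with $\#\mathcal I_M\simeq M^{3-1/8}$, together with:
\begin{itemize}
\item disjoint balls in $Q_M$, of radius $3/M$ and centres $\eta_\iota$, $\iota\in\mathcal I_M$;
\item unit vectors $n_\iota\in\RR^3$, $\iota\in\mathcal I_M$, such that the angles between the lines $\RR n_\iota$ are $\gtrsim M^{-3/2+1/16}$.
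\end{itemize}
For $\iota\in\mathcal I_M$, let $t=(t_1,t_2,t_3)$ be orthonormal coordinates centred at $\eta_\iota$, with first axis along $n_\iota$. Let $\tilde\phi\ge0$ be smooth, equal to $1$ for $|z|\le1$ and supported in $|z|\le2$. Define
\[
\psi_\iota=M^{-5}f_\Theta(M^4t_1,Mt_2,Mt_3),\qquad\gamma_\iota=M^{-1}(t_1^2+M^{-8})^{1/2}\,\tilde\phi(Mt).
\]
On the support of $\psi_\iota$ we have $|t_1|\le M^{-4}$ and $|t|\le M^{-1}$. Differentiating twice, we find for all $v\in\RR^3$ that
\begin{equation}\label{eq:hessians}
\begin{aligned}
|\psi_\iota''[v]|&\le C_1\big(M^3(n_\iota\cdot v)^2+|v|^2\big),\\
\gamma_\iota''[v]&\ge c_1M^3(n_\iota\cdot v)^2\,\chr_{\supp\psi_\iota}-C_1|v|^2,
\end{aligned}
\end{equation}
with $c_1,C_1>0$ independent of $M$ and $\iota$. For signs $\varepsilon_\iota=\pm1$, to be chosen below, set
\[
\Psi_M=\sum_{\iota\in\mathcal I_M}\varepsilon_\iota\psi_\iota,\qquad\Psi=\sum_M\Psi_M,\qquad\Gamma=\frac{C_1}{c_1}\sum_M\sum_{\iota\in\mathcal I_M}\gamma_\iota.
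\]
The series converge uniformly, and terms with different indices have disjoint supports. By \eqref{eq:hessians}, the Hessians of the partial sums of $\Gamma$ and of $\Gamma+\Psi$ are uniformly bounded below. So, for a large constant $C_2$, the functions $C_2\jb{\eta}+\Gamma+\Psi$ and $C_2\jb{\eta}+\Gamma$ are positive and convex on $\RR^3$. Put
\[
\rho_1=C_2|\xi|+(\Gamma+\Psi)^\sharp,\qquad\rho_2=C_2|\xi|+\Gamma^\sharp.
\]
These functions are even and $1$-homogeneous. They are positive and convex on each of the half-spaces $\pm\xi_4>0$, and they equal $C_2|\xi|$ where $|\xi_4|<|\xi'|$. Hence they are norms.

\subsection{The lower bound}

Let $u_\iota=\Four^{-1}(\beta\psi_\iota^\sharp)$. The multiplier $\beta\psi_\iota^\sharp$ is obtained from $M^{-5}\beta f_\Theta^\sharp$ by a linear substitution. The dual substitution $x\mapsto y$ satisfies
\[
y_1=M^{-4}\,n_\iota\cdot x',\qquad|(y_2,y_3)|=M^{-1}|x'-(n_\iota\cdot x')n_\iota|,\qquad y_4=x_4+\eta_\iota\cdot x'.
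\]
Let $X_\iota$ be the preimage of $Y$. By Lemma \ref{lem:model}, $\int_{X_\iota}|u_\iota|\gtrsim M^{-5+9/4}$.

For $x\in X_\iota$, the vector $x'$ is nonzero and makes an angle $O(M^{-3/2})$ with $\RR n_\iota$. So, for large $M$, the sets $X_\iota$ with $\iota\in\mathcal I_M$ are disjoint. They are also contained in $M^6\BB$. The average of $|\sum_\iota\varepsilon_\iota u_\iota(x)|$ over all choices of signs is at least $\max_\iota|u_\iota(x)|$. We can therefore choose the signs so that
\[
\|\Four^{-1}(\beta\Psi_M^\sharp)\|_{L^1(M^6\BB)}\gtrsim M^{3-1/8-5+9/4}=M^{1/8}.
\]

Now consider $m_M=\beta\,(\exp(-i\Psi_M^\sharp)-1)$. By Lemma \ref{lem:model}, $\|\tilde\beta\psi_\iota^\sharp\|_A\lesssim M^{-2}$. Since the $\psi_\iota$ have disjoint supports, expanding the exponential gives
\[
\|m_M+i\beta\Psi_M^\sharp\|_A\lesssim M^3M^{-4}=M^{-1}.
\]
Let $p_0=200/199$. By H\"older's inequality on $M^6\BB$,
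\begin{equation}\label{eq:blowup}
\|\check m_M\|_{p_0}\gtrsim M^{1/8-24/200}\longrightarrow\infty.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $\chi\in C_c^\infty(\RR^4)$ be real and equal to $1$ on $3\BB$. Suppose that both $\chi e^{-i\rho_1}$ and $\chi e^{-i\rho_2}$ belong to $\mathcal M_{p_0}$. Then so does
\[
\beta\,\big(\chi e^{-i\rho_1}\,\overline{\chi e^{-i\rho_2}}-\chi^2\big)=\beta\,(\exp(-i\Psi^\sharp)-1)=\sum_Mm_M.
\]
We can isolate $m_M$ by multiplying by $\tilde\beta(\xi_4)$ and by a bump function of $\xi'/\xi_4$ adapted to $Q_M$. These cutoffs are linear images of a single test function, so the $m_M$ are bounded in $\mathcal M_{p_0}$. As $\check m_M=m_M(D)\check\chi$, this contradicts \eqref{eq:blowup}.

So one of the two norms, say $\rho_*$, satisfies $\chi e^{-i\rho_*}\notin\mathcal M_{p_0}$. It follows that $\jb{\xi}^{-s}e^{-i\rho_*}\notin\mathcal M_{p_0}$ for every $s$. Since $\mathcal M_p\subseteq\mathcal M_{p_0}$ for $1\le p\le p_0$, the theorem is proved for $d=4$.

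For $d>4$, take $\rho(\xi,\tilde\xi)=\rho_*(\xi)+|\tilde\xi|$ on $\RR^4\times\RR^{d-4}$. If the operator in the statement were bounded on $L^{p_0}$, then for any nonzero test function $\tilde\chi$ the tensor product $\chi e^{-i\rho_*}\otimes\tilde\chi e^{-i|\tilde\xi|}$ would be an $L^{p_0}$-multiplier. Testing on product functions would give $\chi e^{-i\rho_*}\in\mathcal M_{p_0}$, a contradiction.
\end{proof}

\end{document}
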